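\documentclass[11pt, reqno]{amsart}
\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title[Area-Minimizing Pairs of Planes]{Slicing and Area-Minimizing Pairs of Unoriented Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the union of two transverse $m$-planes is a minimal set in the sense of Almgren, and when it minimizes area mod $2$, provided no characteristic angle exceeds a fixed fraction of the sum of the angles. In this range the answers are that the sum be at least $2\pi/3$, as conjectured by Morgan, and at least $\pi$. For equal angles and $m\geq 6$, we solve both of the associated Plateau problems for every value of the angle.
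\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Statement of Results:} Two $m$-planes which meet only at the origin, $m\geq2$, are congruent to a pair
\[
P_1=\R^m,\qquad P_2=e^{i\Theta}\R^m
\]
in $\C^m$, where $\Theta$ is diagonal with entries $0<\theta_1\leq\dots\leq\theta_m\leq\frac{\pi}{2}$. These are the characteristic angles of the pair, and we write $\Phi=\theta_1+\dots+\theta_m$. Let $B_i$ be the unit disk in $P_i$ and $b_m$ its volume.

The set $P_1\cup P_2$ is \emph{Almgren minimal} \cite{Al} if $\HH^m(F(B_1\cup B_2))\geq 2b_m$ for every Lipschitz map $F$ of $\C^m$ which is the identity outside the unit ball. This is the soap film problem, in which sheets that are pressed together are counted once. The pair is \emph{area minimizing mod $2$} if every rectifiable chain mod $2$ with boundary $\partial B_1+\partial B_2$ has area at least $2b_m$. Morgan conjectured that the pair is Almgren minimal exactly when $\Phi\geq\frac{2\pi}{3}$; see \cite{Mo2,La3,Li1}. We will prove:

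\begin{theorem}
\label{main_thm}
There is a constant $N$, independent of $m$, with the following property. Let $P_1,P_2$ be a pair of $m$-planes as above with $\Phi\geq N\theta_m$. Then:
\begin{enumerate}
\item $P_1\cup P_2$ is Almgren minimal if and only if $\Phi\geq\frac{2\pi}{3}$.
\item $P_1\cup P_2$ is area minimizing mod $2$ if and only if $\Phi\geq\pi$.
\end{enumerate}
\end{theorem}

The necessity of these conditions holds for all pairs and is due to Lawlor \cite{La1,La3}; what is new is their sufficiency. It follows that both criteria are valid for every pair whose angles are at most $\frac{2\pi}{3N}$, however unequal they may be. It also follows that every pair with $\Phi\geq\frac{N\pi}{2}$ is minimizing in both senses.

For oriented planes and oriented competitors, the corresponding question was answered by the angle criterion of Nance \cite{Na} and Lawlor \cite{La1}. That theorem shows that the pair is minimizing with both relative orientations exactly when $\Phi\geq\pi$. It rests on a calibration and says nothing about non-orientable competitors. For the two problems above, the sufficient conditions known to us are of three kinds. Orthogonal planes are minimizing by a projection argument, cf. \cite{Mo1}. For $m\geq3$, Lawlor's curvature criterion \cite{La2} applies when the smallest angle exceeds a bound which is larger than $\frac{\pi}{m}$. Finally, Liang \cite{Li1,Li2} has shown by compactness that planes sufficiently close to orthogonal are Almgren minimal. When $\frac{2\pi}{3}\leq\Phi<\pi$, the cones in Theorem \ref{main_thm} are Almgren minimal but do not minimize area mod $2$, so no area-nonincreasing retraction onto them exists.

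We have not computed $N$. For equal angles one can take $N=6$, and we obtain more. Call $S_1\cup S_2$ a \emph{spanning film} if each $S_i$ is a rectifiable chain mod $2$ with $\partial S_i=\partial B_i$. Each of the sets $F(B_1\cup B_2)$ above contains a spanning film.

\begin{theorem}
\label{equal_thm}
Let $m\geq6$, and suppose $\theta_1=\dots=\theta_m$. The least value of $\HH^m$ on spanning films is
\begin{equation}
\label{film_value}
2b_m\sin\left(\frac{\Phi_0}{2}+\frac{\pi}{6}\right),\qquad \Phi_0=\min\left(\Phi,\frac{2\pi}{3}\right).
\end{equation}
The least area of a chain mod $2$ with boundary $\partial B_1+\partial B_2$ is
\begin{equation}
\label{chain_value}
2b_m\sin\left(\frac{\Phi_0}{2}\right),\qquad \Phi_0=\min(\Phi,\pi).
\end{equation}
In each problem the minimizer is unique up to null sets and is $SO(m)$-invariant.
\end{theorem}

These theorems do not settle Morgan's conjecture in full. They leave open the pairs with $\frac{2\pi}{3}\leq\Phi<N\theta_m$ which are not covered by Theorem \ref{equal_thm}, and in particular pairs of $2$-planes in $\R^4$.

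\subsection*{Averaging, Slicing and Calibrations:} Our argument for equal angles resembles the method by which Hoisington \cite{Ho}, following Croke \cite{Cr}, bounds the energy of a mapping of a projective space. A pointwise inequality bounds the functional below by an average of lengths or areas, and topology bounds each term of the average below by the solution of a low-dimensional problem. In Theorem \ref{equal_thm} we average over a family of $(m+1)$-dimensional cones indexed by $S^{m-1}$. A spanning film meets almost every one of them in a network joining three terminals, so the low-dimensional problem is Steiner's. Curved slices were used in area minimization by Lawlor and Morgan \cite{LM2,La4}; our contribution is the choice of the slices.

For unequal angles, a sharp pointwise inequality must be an equality along Lawlor's special Lagrangian necks, which have no rotational symmetry. We will construct a map from a conical region in $\C^m$ to $\R^{m+1}$ which is adapted to these necks. The image of any competitor separates the target, and so acquires orientations whether or not the competitor has them. The average over slices is then replaced by the paired calibration argument of Lawlor and Morgan \cite{LM1}. The idea of letting the map vanish at the edge of a conical region comes from \cite{La2}.

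\subsection*{Outline and Notation:} In Section \ref{families} we will set up coordinates near a path of planes, and in Section \ref{equal} we will prove Theorem \ref{equal_thm}. Section \ref{necks} describes Lawlor's necks and reproves the necessity statements. Section \ref{unequal} contains the rest of the proof of Theorem \ref{main_thm}.

Chains are compactly supported, rectifiable and taken mod $2$, and we identify them with rectifiable sets. We use their slicing theory and the area and coarea formulas as in \cite{Fe}. Forms carry the Euclidean norm, which bounds their values on unit simple multivectors.

\section{Linear Families of Planes}
\label{families}

In this section, we will assign a nearest plane to each point close to a path of planes. A \emph{linear family} is a path $e^{i(A+sD)}\R^m$, $0\leq s\leq\Phi$, where $A$ and $D$ are real diagonal matrices, $D>0$ and $\tr D=1$. For $\zeta\in\C^m$ and $s\in[0,\Phi]$ put
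\[
y+iv=e^{-i(A+sD)}\zeta,\qquad H=\langle Dy,v\rangle,\qquad t=\frac{|Dv|^2}{|Dy|^2}.
\]
Then $\partial_sH=|Dv|^2-|Dy|^2$.

\begin{definition}
Fix $t_0\leq1$. We call $s$ a \emph{foot} of $\zeta\neq0$ if $t<t_0$ and either $H=0$, or $s=0$ and $H<0$, or $s=\Phi$ and $H>0$.
\end{definition}

\begin{lemma}
\label{foot_lemma}
Suppose that $t_0=\frac1{10}$ and $\Phi\|D\|\leq\frac{2\pi}{3}$, or that $t_0=1$, $D=\frac1mI$ and $\Phi\leq\frac{m\pi}{2}$. Then each $\zeta$ has at most one foot. Having a foot is an open condition on $(\zeta,A,D)$, and locally the foot is either constant or the truncation to $[0,\Phi]$ of a smooth solution of $H=0$.
\end{lemma}

\begin{proof}
If $s_1<s_2$ are feet, then $H(s_1)\leq0\leq H(s_2)$. We will contradict this by showing that $\partial_sH<0$ on $[s_1,s_2]$. In the first case,
\[
v_j(s)=\frac{\sin((s_2-s)D_j)\,v_j(s_1)+\sin((s-s_1)D_j)\,v_j(s_2)}{\sin((s_2-s_1)D_j)},
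\]
and both coefficients are at most $2/\sqrt3$. Since $|Dv(s_i)|^2<\frac1{11}|D\zeta|^2$, we get $|Dv(s)|^2<\frac{16}{33}|D\zeta|^2$, and so $|Dv|<|Dy|$. In the second case $\partial_sH=-m^{-2}\operatorname{Re}(e^{-2is/m}\sum\zeta_j^2)$. This sinusoid is negative at two points at most half a period apart, and hence between them. The last assertion follows from the implicit function theorem.
\end{proof}

Now evaluate $y$ and $v$ at the foot. Define $\R^m$-valued $1$-forms $e,f$ by $e+if=e^{-i(A+sD)}d\zeta$, and put
\[
L=|Dy|,\qquad n=\frac{Dy}{L},\qquad p=\frac{Dv}{L},\qquad \sigma=L\,ds.
\]
Thus $|p|^2=t$. At a given point we take components in an oriented orthonormal basis of $\R^m$ which begins with $n$ and in which $p=(p_1,p_2,0,\dots,0)$. The $e_k$ and $f_k$ form an orthonormal coframe of $\C^m$. On the branch $H=0$ we have $\langle p,dy\rangle+dv_1=0$, so that
\begin{equation}
\label{basic_formulas}
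dy=e+p\sigma,\qquad dv=f-n\sigma,\qquad (1-t)\sigma=f_1+\langle p,e\rangle.
\end{equation}
On a branch where $s$ is constant, the last equation is replaced by $\sigma=0$.

\begin{remark}
\label{branch_remark}
Our maps will be locally Lipschitz and locally assembled from finitely many smooth branches. At almost every point of a rectifiable set, the tangential derivative of such a map is that of a branch in use at the point. It is therefore enough to estimate each branch where it is used.
\end{remark}

\section{Equal Angles}
\label{equal}

In this section, we will prove Theorem \ref{equal_thm}. We use the family with $A=0$, $D=\frac1mI$ and $t_0=1$, which joins $P_1$ to $P_2$. Let $\Phi_0$ be as in (\ref{film_value}) or (\ref{chain_value}), and let $\eta=\Phi_0/\Phi\leq1$. On the open set $\Omega$ of points with a foot, define
\[
x=\frac{y}{|y|}\in S^{m-1},\qquad w=\left(|y|^2-|v|^2\right)^{\frac m2}e^{i\eta s}\in\C.
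\]
The function $w$ tends to $0$ at $\partial\Omega$. It equals $w_1=1$ on $\partial B_1$ and $w_2=e^{i\Phi_0}$ on $\partial B_2$, and $x$ maps each of these spheres isometrically to $S^{m-1}$. Let $dA$ be the volume form of $S^{m-1}$.

\begin{lemma}
\label{equal_lemma}
If $m\geq6$, then $|dw\wedge x^*dA|\leq m(1-t^2)$ on every unit simple $m$-vector.
\end{lemma}

\begin{proof}
Let $Q=\sum\zeta_j^2$. Then $|y|^2-|v|^2=\operatorname{Re}(e^{-2is/m}Q)$, and $e^{-2is/m}Q$ is positive where $H=0$. The differential of $Q$ has operator norm $2|\zeta|$, and $\eta\leq1$. So on each branch the operator norm of $dw$ is at most
\[
m\left(|y|^2-|v|^2\right)^{\frac m2-1}|\zeta|=m|y|^{m-1}(1-t)^{\frac m2-1}\sqrt{1+t}.
\]
We also have $x^*dA=|y|^{1-m}dy_2\wedge\dots\wedge dy_m$, and $dy_k=e_k$ for $k\geq3$. Where $H=0$ we have $p_1=0$, and (\ref{basic_formulas}) gives $dy_2=(e_2+p_2f_1)/(1-t)$. Where $s$ is constant, $dy_2=e_2$. In both cases $|dy_2|\leq\sqrt{1+t}/(1-t)$. The product of these bounds is $m(1-t)^{\frac m2-2}(1+t)\leq m(1-t^2)$.
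\end{proof}

\begin{proof}[Proof of Theorem \ref{equal_thm}]
Let $S$ be a competitor of finite area in either problem, and let $S_{x_0}=S\cap\Omega\cap\{x=x_0\}$. By Lemma \ref{equal_lemma} and the coarea formula,
\begin{equation}
\label{average}
\HH^m(S)\geq\int_{S\cap\Omega}(1-t^2)\,d\HH^m\geq\frac1m\int_{S^{m-1}}\left(\int_{S_{x_0}}|dw|\right)dA(x_0).
\end{equation}

Suppose $S=S_1\cup S_2$ is a spanning film. For almost every small $\epsilon$, the part of $S_i$ where $|w|>\epsilon$ has compact support in $\Omega$, and its boundary is $\partial B_i$ plus a chain in $\{|w|=\epsilon\}$. Slice this part by $x$, push the slices forward by $w$ and let $\epsilon\to0$ along a sequence. For almost every $x_0$ the resulting $1$-chains converge in mass, because the inner integral in (\ref{average}) is finite. The boundary of the limit differs from $[w_i]$ by a $0$-chain supported at the origin, so by parity it is $[w_i]+[0]$. Up to a null set, the limit therefore contains an arc from $w_i$ to $0$.

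It follows that $\int_{S_{x_0}}|dw|$ is at least the length $\ell$ of the shortest network $\Gamma$ joining $0$, $w_1$ and $w_2$. This network is unique. It is the Steiner tripod if $\Phi_0<\frac{2\pi}{3}$ and the union of two radii if $\Phi_0=\frac{2\pi}{3}$, and $\ell=2\sin(\frac{\Phi_0}{2}+\frac\pi6)$.

If $S$ is a chain with boundary $\partial B_1+\partial B_2$, the same argument gives a $1$-chain with boundary $[w_1]+[w_2]$. In this case we let $\Gamma$ be the segment from $w_1$ to $w_2$, of length $\ell=2\sin\frac{\Phi_0}{2}$. In both problems, (\ref{average}) gives $\HH^m(S)\geq b_m\ell$.

On $\Omega\cap\{t=0\}$ the map $(x,w)$ is injective. Let $S_\Gamma$ be the subset where $w\in\Gamma$. If $\eta<1$, then $S_\Gamma$ is $B_1\cup B_2$ less the origin. If $\eta=1$, it consists of the points $w^{1/m}x$, and its area element is $\frac1m|dw|\,dA$. Thus $S_\Gamma$ is a competitor of area $b_m\ell$.

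Suppose equality holds for $S$. By (\ref{average}), almost all of $S$ lies in $\Omega\cap\{t=0\}$, and for almost every $x_0$ the set $w(S_{x_0})$ contains almost all of $\Gamma$. So $S$ contains almost all of $S_\Gamma$. Since their areas agree, the two sets coincide up to a null set.
\end{proof}

\section{Lawlor's Necks}
\label{necks}

In this section, we will describe the path of planes swept out by the necks of \cite{La1}. For equal angles it is the linear family used above. In general its velocity $D(s)$ is not constant, and solves
\begin{equation}
\label{ode}
D'=2\cot s\,\left(D^2-(\tr D^2)D\right).
\end{equation}
We write $\varphi(s)=\int_0^sD$.

\begin{lemma}
\label{path_lemma}
Let $0<s_*\leq\min(\frac\pi2,\frac\Phi2)$. There is a solution of (\ref{ode}) on $(0,s_*]$, by positive diagonal matrices of trace $1$, such that
\begin{equation}
\label{endpoint}
\Theta=2\varphi(s_*)+(\Phi-2s_*)D(s_*).
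\end{equation}
Its entries are bounded away from $0$. With $\delta=\|D(s_*)\|$, it satisfies
\begin{equation}
\label{path_bounds}
\|D\|\leq\delta,\qquad |D_j'|\leq\frac{2\delta}{s}D_j,\qquad \Phi\delta\leq(1+2\delta)\theta_m\leq3\theta_m.
\end{equation}
\end{lemma}

\begin{proof}
Equation (\ref{ode}) preserves the simplex of nonnegative diagonal matrices of trace $1$, and each of its open faces. The right side of (\ref{endpoint}), divided by $\Phi$, is therefore a continuous function of $D(s_*)$ which maps each face into itself. Such a map of a simplex is onto, and this gives the solution.

The number $\tr D^2$ lies between the least and greatest entries of $D$. So as $s$ decreases, the greatest entry does not increase and the least does not decrease. This gives the lower bound on the entries and the first two inequalities. The second implies $D_j(s)\geq(s/s_*)^{2\delta}D_j(s_*)$, so that $\varphi_j(s_*)\geq s_*D_j(s_*)/(1+2\delta)$. The third now follows from (\ref{endpoint}).
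\end{proof}

\begin{proposition}[Lawlor \cite{La1,La3}]
\label{necessity}
If $\Phi<\pi$, then $P_1\cup P_2$ is not area minimizing mod $2$. If $\Phi<\frac{2\pi}{3}$, it is not Almgren minimal.
\end{proposition}

\begin{proof}
Take $s_*=\Phi/2$, and define a diagonal matrix $r(s)$ by $r'=-\cot s\,Dr$ and $r(s_*)=D(s_*)^{-1/2}$. By (\ref{ode}), $Dr^2$ is a scalar matrix for all $s$. Thus $Drx$ is normal to the ellipsoid $r(s)S^{m-1}$ at $rx$. This ellipsoid encloses a volume $V(s)=V_0/\sin s$.

The neck is the image of $(s,x)\mapsto e^{i\varphi(s)}r(s)x$. Its velocity in $s$ is $-e^{i\varphi}e^{-is}Drx/\sin s$. This is orthogonal to the level sets of $s$, and its length is $1/\cos s$ times the normal speed of the ellipsoids. The part of the neck with $s\geq\epsilon$ therefore has area
\[
\int_\epsilon^{s_*}\frac{|V'|}{\cos s}\,ds=V_0(\cot\epsilon-\cot s_*).
\]
The projection of the level $s=\epsilon$ to $P_1$ encloses a volume $V_0\cot\epsilon+O(\epsilon)$.

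As $s\to0$, the entries of $r$ are comparable to $s^{-1/m}$ and the tangent planes are within $O(s)$ of $P_1$. The end of the neck is thus the graph over $P_1$ of a function which is $O(|y|^{1-m})$, with gradient $O(|y|^{-m})$. Cutting this function off at radius $R$ changes the area by $O(R^{-m})$. We obtain a surface $\Lambda$ which agrees with $P_1$ far away, is bounded by an ellipsoid in $e^{i\Theta/2}\R^m$, and has less area than $P_1$ by an amount as close to $V_0\cot s_*$ as we wish.

The reflection $\jmath(\zeta)=e^{i\Theta}\bar\zeta$ fixes that ellipsoid pointwise and exchanges $P_1$ and $P_2$. So $\Lambda+\jmath(\Lambda)$ is a competitor mod $2$ with less area than the pair. Adding the solid ellipsoid gives the image of $P_1\cup P_2$ under a Lipschitz map which is the identity far away. The area saved is then as close as we wish to $V_0(2\cos s_*-1)/\sin s_*$, which is positive if $s_*<\frac\pi3$.
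\end{proof}

\section{Unequal Angles}
\label{unequal}

In this section, we will prove the sufficiency statements in Theorem \ref{main_thm}. Let $s_*=\frac\pi3$ for Part (1) and $s_*=\frac\pi2$ for Part (2), and suppose $\Phi\geq2s_*$. Take $D$, $\varphi$ and $\delta$ from Lemma \ref{path_lemma}. Since $\delta\leq3/N$, we may assume that $\delta$ is smaller than any given absolute constant. In particular, $\Phi\delta\leq\frac{2\pi}{3}$. All constants implied by $O(\cdot)$ in this section are absolute.

\subsection*{The target:} Let $X=[0,2s_*]\times\R^m$, with coordinates $(\tau,\xi)$, and extend $D$ by $D(2s_*-\tau)=D(\tau)$. Because $\tr D=1$, each continuous, piecewise smooth function $h(\tau)$ gives a divergence-free vector field $Y_h=(h,-h'D(\tau)\xi)$. With $d^m\xi=d\xi_1\wedge\dots\wedge d\xi_m$, its flux form is
\[
\omega_h=h\,d^m\xi+h'\,d\tau\wedge\iota_{D(\tau)\xi}\,d^m\xi.
\]

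For Part (2) we use the single \emph{profile} $h=\cos\tau$. For Part (1) we use three profiles, defined on $[0,\frac\pi3]$ by
\[
h_0=\begin{cases}\cos\tau,&0\leq\tau\leq\frac\pi{12},\\ \cos\left(\frac\pi8-\frac\tau2\right),&\frac\pi{12}\leq\tau\leq\frac\pi4,\\ 1,&\frac\pi4\leq\tau\leq\frac\pi3,\end{cases}
\qquad h_1=\cos\tau,\qquad h_2=h_0-h_1.
\]
We extend them so that $\tau\mapsto\frac{2\pi}{3}-\tau$ preserves $h_0$ and exchanges $h_1$ and $h_2$. They are continuous, $h_0=h_1+h_2$, and $h_1(0)=h_2(\frac{2\pi}{3})=1$. On $[0,s_*]$ every profile satisfies $|h|\leq1$ and $h'=O(\tau)$.

The following takes the place of Lemma \ref{equal_lemma}.

\begin{proposition}
\label{map_prop}
There are an open set $\Omega\subset\C^m$ containing $(P_1\cup P_2)\setminus\{0\}$ and a locally Lipschitz map $R=(\tau,\xi):\Omega\to X$ such that:
\begin{enumerate}
\item $R(y)=(0,y)$ and $R(e^{i\Theta}y)=(2s_*,y)$ for $y\in\R^m\setminus\{0\}$.
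\item $\xi$ tends to $0$ at $\partial\Omega$.
\item $|R^*\omega_h|\leq1$ on almost every tangent plane of any $m$-rectifiable subset of $\Omega$, for each profile $h$.
\end{enumerate}
\end{proposition}

\subsection*{Construction of the map:} The coefficient $\cot s$ in (\ref{ode}) is unbounded, so we cannot simply project to the nearest plane of the path $\varphi$. We use its tangent lines instead. For $0<\rho\leq s_*$, consider the linear family with phases
\[
\varphi(\rho)+(s-\rho)D(\rho),\qquad 0\leq s\leq\Phi,
\]
and $t_0=\frac1{10}$. The quantities of Section \ref{families} are now functions of $(\rho,\zeta)$. Put
\[
a=\frac{|p|}{16\delta},\qquad \beta=L\,d\rho,\qquad \varepsilon=\delta\,\frac{a+\rho-s}{\rho}.
\]

\begin{lemma}
\label{derivative_lemma}
Suppose $\max(s,a)\leq\rho$, so that $\varepsilon\leq2\delta$. On the branch $H=0$,
\begin{align}
dy&=e+p\sigma+O(\varepsilon\delta a)\beta,\label{dy}\\
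(1-t)\sigma&=f_1+\langle p,e\rangle+O(\varepsilon)\beta,\label{ds}\\
L\,da&=\tfrac1{16}f^*+O(\delta a)+O(\varepsilon)\beta\qquad(a>0).\label{da}
\end{align}
Here $f^*$ is a combination of $f_2,\dots,f_m$ of norm at most $1$, and $O(\delta a)$ stands for a $1$-form on $\C^m$. If $s=\rho$, the coefficient of $\beta$ in (\ref{ds}) is exactly $2p_1\cot s$. On the branch $s=0$ we have $\sigma=0$, and (\ref{dy}) and (\ref{da}) hold with $f_1$ also allowed in $f^*$.
\end{lemma}

\begin{proof}
The differential of the phase is $D\,ds+(s-\rho)D'd\rho$. Therefore
\[
dy=e+p\sigma+(s-\rho)\frac{D'v}{L}\beta,\qquad dv=f-n\sigma-(s-\rho)\frac{D'y}{L}\beta.
\]
By (\ref{path_bounds}), the coefficients of $\beta$ are $O(\varepsilon\delta a)$ and $O(\varepsilon)$. Where $H=0$, (\ref{ode}) gives $\langle D'y,v\rangle=2L^2p_1\cot\rho$, so $dH=0$ reads
\begin{equation}
\label{constraint}
\langle p,dy\rangle+dv_1+2p_1\cot\rho\,\beta=0.
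\end{equation}
This gives (\ref{ds}). Differentiating $a$ gives
\[
L\,da=\frac{\langle Dp,dv\rangle}{16\delta|p|}-a\langle Dn,dy\rangle+O\left(\frac{\delta a}{\rho}\right)\beta.
\]
We have $|Dp|\leq\delta|p|$ and $dv_k=f_k+O(\varepsilon)\beta$ for $k\geq2$. Also $dv_1=O(\delta a)+O(\varepsilon)\beta$ by (\ref{constraint}). This proves (\ref{da}). On the branch $s=0$ we have $dv_1=f_1+O(\varepsilon)\beta$ instead.
\end{proof}

By (\ref{endpoint}), the reflection $\jmath(\zeta)=e^{i\Theta}\bar\zeta$ preserves the family with $\rho=s_*$. It replaces $s$ by $\Phi-s$ and fixes $y$ and $a$. Consider the points which have a foot in this family with $a\leq s_*$. Divide them into the sets $\Omega_1$, $\Omega_0$ and $\jmath(\Omega_1)$ on which, respectively, $s\leq s_*$, $s_*\leq s\leq\Phi-s_*$ and $s\geq\Phi-s_*$. On $\Omega_0$ we keep $\rho=s_*$. On $\Omega_1$ we choose $\rho$ as follows.

Fix $\zeta\in\Omega_1$, and let $I$ be the set of $\rho\in(0,s_*]$ for which $\zeta$ has a foot with $\max(s,a)\leq\rho$. This set contains $s_*$. It is relatively closed, because $t=O(\delta^2)$ stays away from $t_0$ on it. Wherever $\max(s,a)=\rho$, Lemma \ref{derivative_lemma} shows that the one-sided derivatives of $\max(s,a)-\rho$ in $\rho$ are $-1+O(\delta)<0$. So there are two possibilities. Either $I=[\rho(\zeta),s_*]$, where $\rho(\zeta)$ is the unique solution of
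\begin{equation}
\label{rho}
\rho=\max(s,a),
\end{equation}
or $I=(0,s_*]$, in which case we put $\rho(\zeta)=0$.

The same facts show that $\rho(\zeta)$ is continuous, and by the implicit function theorem it is piecewise smooth where it is positive. If $\rho(\zeta)=0$, then letting $\rho\to0$ shows that $\zeta\in P_1$. Conversely $\rho(e^{i\varphi(r)}y)=r$, so $\rho$ vanishes on $P_1$ by continuity. On $P_1$ we put $s=a=0$ and $y=\zeta$. From now on, all quantities on $\Omega_1$ are evaluated at $\rho(\zeta)$.

We extend $a$ to $\jmath(\Omega_1)$ by symmetry. It equals $s_*$ at the nonzero boundary points of $\Omega_1\cup\Omega_0\cup\jmath(\Omega_1)$, so $\Omega=\{a<\frac14\}$ is open. Let $g=(1-16a^2)^2$, and write $g'$ for its derivative in $a$. With $z=16a^2\in[0,1)$, we have
\begin{equation}
\label{cutoff}
g^2+\left(\frac{g'}{16}\right)^2=(1-z)^2(1-z+z^2)\leq1-16a^2,\qquad \left(g+\frac{|g'|}{a}\right)|\log g|=O(a^2).
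\end{equation}

In Part (1) we need a correction near $s=s_*$, where three sheets of Lawlor's competitor meet. Let $\chi(s)\in[0,1]$ be a fixed smooth function, equal to $0$ for $s\leq\frac\pi{12}$ and to $1$ for $s\geq\frac\pi4$. Put
\[
k=64\delta a,\qquad \psi(s,a)=\chi(s)\,k\min(s_*-s,k).
\]
In Part (2) let $\psi=0$. Finally, let $M(s)=\exp(-\int_0^s\tan r\,D(r)\,dr)$. Define $R$ on $\Omega$ by:
\begin{align*}
&\text{(0) on $\Omega_0$:}&&\tau=s_*,&&\xi=g^{D(\rho)}y;\\
&\text{(I) on $\Omega_1$, where $a\leq s=\rho$:}&&\tau=s+\psi,&&\xi=g^{D(\rho)}y;\\
&\text{(II) on $\Omega_1$, where $s\leq a=\rho$:}&&\tau=s,&&\xi=M(s)^{-1}M(\rho)\left(\frac{g\cos s}{\cos\rho}\right)^{D(\rho)}y.
\end{align*}
On $P_1$ this means $\xi=y$. On $\jmath(\Omega_1)$ put $R(\jmath\zeta)=(2s_*-\tau(\zeta),\xi(\zeta))$. In case (II) we have $s<\frac14<\frac\pi{12}$, so the formulas agree wherever two of them apply.

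\begin{proof}[Proof of Proposition \ref{map_prop}]
Part (1) holds by construction. Part (2) holds because the entries of $D$ are bounded away from $0$. The formulas below show that $dR$ is locally bounded up to $P_1\setminus\{0\}$, so $R$ is locally Lipschitz. Along $P_1$, Part (3) just says that $|h(0)|\leq1$. By symmetry and Remark \ref{branch_remark}, it remains to prove that in cases (0), (I) and (II), away from $P_1$,
\begin{equation}
\label{goal}
|R^*\omega_h|^2\leq g^2+\left(\frac{g'}{16}\right)^2+O(\delta a^2).
\end{equation}
By (\ref{cutoff}), this is at most $1$ when $\delta$ is small. Where $a=0$ we have $dg=d\psi=0$, and (\ref{da}) is not needed.

\medskip
\emph{Step 1: the pullback.} In the three cases, $\beta$ is $0$, $\sigma$ and $L\,da$ respectively. In each case Lemma \ref{derivative_lemma} or (\ref{basic_formulas}) shows that $\sigma$ and $\beta$ are $O(1)$, and that their components in the span of the $e_k$ are $O(\delta a)$. In case (0), formulas (\ref{dy}) and (\ref{da}) hold without the terms in $\beta$, by the same calculation. In cases (I) and (II), (\ref{rho}) gives $\varepsilon\leq2\delta a/\rho$. Hence
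\begin{equation}
\label{dg}
L\,dg=\frac{g'}{16}f^*+O(\delta a^2)+O\left(\frac{\delta a^2}{\rho}\right)\beta.
\end{equation}

We claim that
\begin{equation}
\label{pullback}
R^*\omega_h=g\left(h\vartheta_1+h'L\,d\tau\right)\wedge\vartheta_2\wedge\dots\wedge\vartheta_m+O(\delta a^2),\qquad \vartheta=e+p\sigma+n\frac{L\,dg}{g}+q\beta,
\end{equation}
for a vector $q$ with $|q|=O(\delta(|\log g|+a^2)/\rho)$.

In cases (0) and (I), $d\xi=g^D\vartheta$, where $q$ is $(\log g)D'y/L$ plus the coefficient of $\beta$ in (\ref{dy}). Also $\det g^D=g$. The error in (\ref{pullback}) comes only from replacing $D(\tau)$ by $D(s)$. It is $O(\delta a^2)$ because $\psi=O(\delta^2a^2)$, and $\psi$ vanishes for $s\leq\frac\pi{12}$.

In case (II), each profile is $0$ or $\cos\tau$, and $\omega_{\cos}$ is the pullback of $d^m\xi$ by $(\tau,\xi)\mapsto M(\tau)\xi$. We have $M(s)\xi=Ky$, where $K=M(\rho)(g\cos s/\cos\rho)^{D(\rho)}$. Here $\det K=g\cos s$ and
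\[
K^{-1}dK=D\left(\frac{dg}{g}-\tan s\,ds\right)+\log\left(\frac{g\cos s}{\cos\rho}\right)D'\,d\rho.
\]
Since $\log(\cos s/\cos\rho)=O(a^2)$, this gives (\ref{pullback}) with no error term.

\medskip
\emph{Step 2: reduction to a $1$-form.} By (\ref{cutoff}), $g|q|=O(\delta a^2/\rho)$ and $|L\,dg||q|=O(\delta a^2)$. Since $h'L\,d\tau=O(\rho)$, we also have $g|q||h'L\,d\tau|=O(\delta a^2)$. Let $E=e_1\wedge\dots\wedge e_m$. The product in (\ref{pullback}) is affine in $q$, and expanding it gives
\[
R^*\omega_h=\alpha\wedge e_2\wedge\dots\wedge e_m+Z+O(\delta a^2),
\]
where, by (\ref{dg}),
\begin{align*}
\alpha&=gh\,e_1+ghp_1\sigma+gh'L\,d\tau+\frac{hg'}{16}f^*+O\left(\frac{\delta a^2}{\rho}\right)\beta,\\
Z&=gh\left(\sigma\wedge\iota_{p-p_1n}E+\beta\wedge\iota_{q-q_1n}E\right).
\end{align*}
The form $Z$ has norm $O(\delta a)$, and its component along $E$ is $O(\delta^2a^2)$. All of its terms contain $e_1$, whereas the only term of $\alpha\wedge e_2\wedge\dots\wedge e_m$ containing $e_1$ is a multiple of $E$. Therefore $|R^*\omega_h|^2\leq|\alpha|^2+O(\delta a^2)$.

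\medskip
\emph{Step 3: cases (0) and (II).} In case (0), $d\tau=0$. In case (II) we may take $h=\cos s$, and $\sin s\leq a$. Up to a $1$-form of norm $O(\delta a)$ whose $e_1$-component is $O(\delta a^2)$, the form $\alpha$ is respectively
\[
gh\,e_1+\frac{hg'}{16}f^*\qquad\text{or}\qquad g\cos s\,e_1-g\sin s\,f_1+\frac{g'\cos s}{16}f^*.
\]
The coefficients of $f_1$ and $f^*$ are $O(a)$, and $f^*$ is orthogonal to $f_1$ unless $s=0$. This gives (\ref{goal}).

\medskip
\emph{Step 4: case (I).} Here $\beta=\sigma$, and the exact form of (\ref{ds}) gives
\[
\sigma=\frac{f_1+\langle p,e\rangle}{1-t-2p_1\cot s}=\left(1+2p_1\cot s+O\left(\frac{\delta^2a^2}{s^2}\right)\right)\left(f_1+\langle p,e\rangle\right).
\]
We have $\psi_s=O(\delta a)$ and $\psi_a=O(\delta^2a)$. So by (\ref{da}),
\[
L\,d\tau=(1+\psi_s)\sigma+O(\delta^2a)f^*+O(\delta a^2).
\]
Since $h'=O(s)$, the components of $\alpha$ along $e_1$ and $f_1$ are
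\[
g(h+h'p_1)+O(\delta a^2)\qquad\text{and}\qquad g\left(h'+h'\psi_s+2h'p_1\cot s+hp_1\right)+O\left(\frac{\delta a^2}{s}\right).
\]
The rest of $\alpha$ has norm at most $\frac1{16}|g'|+O(\delta a)$. Squaring, and using $a\leq s$, we find
\begin{gather*}
|\alpha|^2\leq g^2J+\left(\frac{g'}{16}\right)^2+O(\delta a^2),\\
J=h^2+h'^2+2h'^2\psi_s+4p_1h'(h+h'\cot\tau).
\end{gather*}

It remains to show that $J\leq1+O(\delta a^2)$. Note that $4|p_1|\leq k$. Also $\psi_s=-k$ on the branch $s_*-s\leq k$ in Part (1), and $\psi_s=O(\delta^2a^2)$ otherwise. There are four cases.

If $h$ is $0$ or $\cos\tau$, then $h+h'\cot\tau=0$ and the bound follows. This cancellation is the reason for choosing the path (\ref{ode}).

If $h=h_0$ and $\tau\geq\frac\pi{12}$, then $1-h^2-h'^2\geq3h'^2$, while the last term of $J$ is at most $3h'^2+O(\delta^2a^2)$.

If $h=h_2$ and $\frac\pi{12}\leq\tau\leq\frac\pi4$, then
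\[
1-h^2-h'^2=2(h_0\cos\tau-h_0'\sin\tau)-h_0^2-h_0'^2\geq2\cos\left(\frac\pi8+\frac\tau2\right)-1\geq\sqrt2-1,
\]
while the other terms of $J$ are $O(\delta)$.

If $h=h_2$ and $\tau\geq\frac\pi4$, then $h=1-\cos\tau$, and
\[
J\leq1-(2\cos\tau-1)+2\psi_s\sin^2\tau+k.
\]
On the branch $s_*-s\leq k$ we have $2\psi_s\sin^2\tau\leq-k$. On the other branch,
\[
2\cos\tau-1\geq\sqrt2\,(s_*-\tau)\geq\sqrt2\,(1-k)(s_*-s)\geq k.
\]
This completes the proof of (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
By Proposition \ref{necessity}, only sufficiency remains. For Part (1), let $S=S_1\cup S_2$ be a spanning film. We will show that $\HH^m(S)\geq2b_m$.

Let $B$ be the unit ball of $\R^m$. For almost every small $\epsilon$, the push-forward by $R$ of the part of $S_i$ where $|\xi|>\epsilon$ is a chain in $X$. Its boundary is $R(\partial B_i)$ plus a cycle in
\[
Z_\epsilon=\left([0,2s_*]\times\epsilon\,\partial B\right)\cup\left(\{0\}\times\epsilon B\right).
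\]
The set $Z_\epsilon$ is a Lipschitz $m$-disk, so this cycle bounds in it. Adding such a filling, we obtain chains $T_i\subset R(S\cap\Omega)\cup Z_\epsilon$ with $\partial T_1=\{0\}\times\partial B$ and $\partial T_2=\{2s_*\}\times\partial B$.

The cycles $T_1+\{0\}\times B$ and $T_2+\{2s_*\}\times B$ are the boundaries of bounded sets $U_1,U_2\subset X$ of finite perimeter. Put
\[
W_1=U_1\cup\left((-1,0)\times B\right),\qquad W_2=(U_2\setminus U_1)\cup\left((2s_*,2s_*+1)\times B\right).
\]
These sets are disjoint, and up to null sets their reduced boundaries meet $X$ only in $T_1\cup T_2$. Let $\nu_1$ and $\nu_2$ be their outer normals. Extend the profiles by constants outside $[0,2s_*]$. The divergence theorem then gives
\[
\int_{\partial^*W_1\cap X}\langle Y_{h_1},\nu_1\rangle=b_m,\qquad \int_{\partial^*W_2\cap X}\langle Y_{h_2},\nu_2\rangle=-b_m.
\]
Subtract the second identity from the first. On the common part of the two boundaries $\nu_2=-\nu_1$, so the integrand there is $\langle Y_{h_0},\nu_1\rangle$. If $\nu$ is a unit normal of $T_1\cup T_2$, we obtain
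\[
2b_m\leq\int_{T_1\cup T_2}\max_{j=0,1,2}|\langle Y_{h_j},\nu\rangle|\,d\HH^m.
\]
By the area formula and Proposition \ref{map_prop}, the part of this integral over $R(S\cap\Omega)$ is at most $\HH^m(S)$. The part over $Z_\epsilon$ tends to $0$ with $\epsilon$. This proves Part (1).

For Part (2), let $S$ be a chain with boundary $\partial B_1+\partial B_2$. The same construction gives a chain $T\subset R(S\cap\Omega)\cup Z_\epsilon$ such that $T+\{0\}\times B+\{\pi\}\times B$ bounds a set $U\subset X$. Attach both of the cylinders above to $U$. The flux of $Y_{\cos}$ out of the resulting set through $T$ is $(\cos0-\cos\pi)b_m=2b_m$. Letting $\epsilon\to0$ as before, we conclude that $\HH^m(S)\geq2b_m$.
\end{proof}

\end{document}
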